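# Scale-invariant X-ray estimates beyond the Katz–Tao exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Drury–Christ mixed-norm conjecture for the X-ray transform on $\mathbb R^d$, $d\ge5$, in the range $p<1+0.59765\ldots(d-1)$, with no loss in any exponent. In all dimensions $d\ge 34$ this also improves the best known Kakeya maximal estimate and the best known lower bounds for the Hausdorff and Minkowski dimensions of Kakeya sets. The proof uses differential entropy along a random walk on points and lines.

## 1. Introduction

Let $d\ge3$ and $n=d-1$. For a function $f$ on $\mathbb R^n\times\mathbb R$ put
$$Xf(x,v)=\int_{\mathbb R}f(x+tv,t)\,dt,\qquad x,v\in\mathbb R^n .$$
The Drury–Christ conjecture asserts that, for $1<p<d$,
$$\|Xf\|_{L^q_v(\mathbb R^n;L^r_x(\mathbb R^n))}\le C\|f\|_{L^p(\mathbb R^d)},\qquad q=\frac{(d-1)p}{p-1},\quad r=\frac{(d-1)p}{d-p}. \tag{1}$$
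These values of $q$ and $r$ are forced by scaling.

Let $f^*_\delta(\xi)$ be the supremum of the averages of $|f|$ over tubes of length $1$, radius $\delta$ and direction $\xi$. Then (1) implies the Kakeya maximal estimate
$$\|f^*_\delta\|_{L^q(S^{d-1})}\le C\delta^{1-d/p}\|f\|_{L^p(\mathbb R^d)}. \tag{2}$$

### Previous results

**X-ray estimates.** Drury [7] proved (1) for $p<(d+1)/2$, and Christ [6] proved it for $p=(d+1)/2$. This is still the range recorded in the 2026 survey in [8, §2]. Local estimates with a loss of derivatives are due to Wolff [19] and Łaba–Tao [12]. For $d\ge6$, Oberlin [13, Theorem 1.1] proved the local version of (1) at
$$p=\tfrac{4d+3}7=1+\tfrac47(d-1),$$
with $q-\epsilon$ and $r-\epsilon$ in place of $q$ and $r$. He also obtained ratios $r/p$ approaching $1+\sqrt2$, but with $p\to\infty$ [13, Theorem 1.2].

**Maximal estimates.** In high dimensions the best result is due to Hickman–Rogers–Zhang [10] and Zahl [20]. It is the $L^p\to L^p$ version of (2), with a loss of $\delta^{-\epsilon}$, for
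$$p\le\max_{2\le k\le d}\min\Big\{d-k+2,\ \frac{d^2+k^2+d-k}{2d}\Big\}=(2-\sqrt2)d+O(1). \tag{3}$$

**Kakeya sets.** Developing Bourgain's arithmetic method [3], Katz and Tao [11] proved the Hausdorff dimension bound $(2-\sqrt2)(d-4)+3$. They also proved the Minkowski dimension bound
$$1+(d-1)/\alpha=1+0.59696\ldots(d-1),\qquad \alpha^3-4\alpha+2=0,\quad \alpha=1.67513\ldots \tag{4}$$
Bloom observed that (4) also holds for Hausdorff dimension; see [16, §1.1].

Much more is known in low dimensions. Wang and Zahl [17] proved the set conjecture for $d=3$. The preprints [14] announce the maximal conjecture for $d=3$ and the set conjecture for $d=4$. We use none of these results.

### New results

The polynomial
$$\Phi(a)=4-8a-7a^2+6a^3-a^4-2a^5+2a^6$$
is strictly decreasing on $[0,\frac12]$. Let $a_*=0.4023498\ldots$ be its zero in this interval, and put
$$p_*(d)=1+(1-a_*)(d-1)=1+0.59765\ldots(d-1).$$

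**Theorem 1.** *If $d\ge5$, then (1) holds for $1<p<p_*(d)$. If $d=3$ or $4$, then (1) holds for $1<p<1+(2-\sqrt2)(d-1)$.*

**Corollary 2.** *Let $d\ge5$. Then (2) holds for $1<p<p_*(d)$, and every Kakeya set in $\mathbb R^d$ has Hausdorff dimension at least $p_*(d)$.*

Theorem 1 extends the known range of (1) in every dimension $d\ge3$. It raises Oberlin's coefficient $4/7=0.571\ldots$ to $0.59765\ldots$, and it removes his $\epsilon$-losses and localization. It also allows $r/p$ to approach $1/a_*=2.485\ldots$ with the optimal $p$.

The dimension bound in Corollary 2 exceeds (4), since $1/(1-a_*)=1.6732\ldots<\alpha$. Equating the two terms in (3) shows that the exponent there is at most $2d+\frac32-(2d^2+2d+\frac14)^{1/2}$. For $d\ge34$ this is less than $(2-\sqrt2)d+0.8$, which is less than $p_*(d)$. So Corollary 2 improves all the high-dimensional bounds above when $d\ge34$.

We do not obtain the endpoint $p=p_*(d)$ in (1). We make no claim about sum-difference exponents for finite sets of slopes.

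### Method and credit

We restate (1) as an entropy inequality, by the duality familiar from Carlen–Cordero-Erausquin [4]. Discrete relatives of this inequality appear in Green–Ruzsa [9] and Pohoata–Zakharov [15]. We then show that the inequality improves itself when applied to suitable subfamilies of lines.

The first two steps of the walk in §5 are continuous versions of the basic and advanced iterations of Katz and Tao [11]. In particular, $\omega_1$ below is a version of their function $\nu$, which is also used in [13]. There are two new ingredients.

1. The heights of points on lines are treated as random variables. All losses from sparse or clustered sets of heights are then controlled by one quantity $\Lambda$, whose total coefficient has the favourable sign. This replaces pigeonholing and Wolff's two-ends reduction [18].
2. If the Katz–Tao argument is nearly sharp for a family of lines, then each slice of the family is efficiently covered by homothetic copies of its direction set. We apply this to a subfamily, and then transport the covering back to the original family (§6). This step goes beyond (4).

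## 2. Entropy preliminaries

We write $h$ for differential entropy and $I(\,\cdot\,;\,\cdot\,)$ for mutual information. We freely use the chain rule, data processing, and the fact that conditioning reduces entropy.

Call a random vector $U\in\mathbb R^N$ *tame* if it has a density $f$ with $\mathbb E|\log f(U)|<\infty$, and $\mathbb E\log(2+|U|)<\infty$.

If $w\ge0$ is integrable, then $\mathbb E[w(U)/f(U)]\le\int w$. For tame $U$ it follows that $\mathbb E\log_+w(U)<\infty$, and Jensen's inequality gives the Gibbs inequality
$$h(U)+\mathbb E\log w(U)\le\log\int w. \tag{5}$$

**Lemma 3.**

1. *Marginals of a tame vector are tame. So are almost all conditional laws of some coordinates given the others.*
2. *If $(U,V)$ and $(V,W)$ are tame, and $U,W$ are independent given $V$, then $(U,V,W)$ is tame.*
3. *If $U$ is tame and $R$ is a nonzero rational function, then $\mathbb E|\log|R(U)||<\infty$. Birational changes of variables preserve tameness.*

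*Proof.* (1) Let $f_1$ be the density of $U_1$, where $U=(U_1,U_2)$. Comparing $f_1$ with $(2+|u_1|)^{-N-1}$ gives $\mathbb E\log_+(1/f_1(U_1))<\infty$. Taking $w=f_1(u_1)(2+|u_2|)^{-N-1}$ gives $\mathbb E\log_+f_1(U_1)<\infty$. The conditional statement follows from Fubini's theorem.

(2) The joint density is $f_{U,V}f_{V,W}/f_V$.

(3) We may assume that $R$ is a polynomial and, after a linear change of variables, monic in the first coordinate. Factor it in that coordinate and apply Hölder's inequality. This shows that $w=|R|^{-\eta}\prod_j(1+|u_j|)^{-2}$ is integrable for small $\eta>0$. Hence $\mathbb E\log_+(1/|R(U)|)<\infty$. The logarithmic moment of $U$ controls $\log_+|R(U)|$. Finally, apply this to the components and the Jacobian of a birational map. ∎

All random vectors below are built by these operations, so the entropies and informations that occur are finite.

The next lemma is a stable form of the logarithmic Hardy–Littlewood–Sobolev inequality [1, 5], without the sharp constant.

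**Lemma 4.** *Let $(W,t)$ be tame, with $t$ real. Let $t_1,t_2,\dots$ be conditionally independent copies of $t$ given $W$. Put*
$$\theta=h(t|W),\quad L(W)=\mathbb E\big[\log|t_1-t_2|\,\big|\,W\big],\quad L=\mathbb EL(W),\quad\Lambda=L-\theta.$$
*Then, for an absolute constant $C$,*
$$\Lambda\ge-C,\qquad h(t_3|t_1,t_2)\le L+C,\qquad \mathbb E\big|\log|t_1-t_2|-L(W)\big|\le8\Lambda+C .$$

*Proof.* Let $\rho=(t_3-t_1)/(t_2-t_1)$. By symmetry, $\mathbb E\log|\rho|=\mathbb E\log|1-\rho|=0$. The function
$$w(\rho)=|\rho|^{-2/3}|1-\rho|^{-2/3}e^{|\log|\rho||/4}$$
is integrable. By (5),
$$\theta\le h(t_3|t_1,t_2)\le L+h(\rho)\le L+C-\tfrac14\mathbb E|\log|\rho||.$$
This proves the first two claims, and also $\mathbb E|\log|\rho||\le4\Lambda+C$. With $l_{ij}=\log|t_i-t_j|$, Jensen's inequality gives
$$\mathbb E|l_{12}-L(W)|\le\mathbb E|l_{12}-l_{34}|\le\mathbb E|l_{12}-l_{13}|+\mathbb E|l_{13}-l_{34}|=2\,\mathbb E|\log|\rho||.\qquad∎$$

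For tame $(W,s)$ with $s$ real, define the multiplicative entropy
$$h^\times(s|W)=h(s|W)-\mathbb E\log|s|.$$
It is unchanged if $s$ is inverted or multiplied by a nonzero rational function of $W$. Let $m$ be any function of $W$, and let $\eta>0$. Applying (5) conditionally with $w(s)=|s|^{-1}e^{-\eta|\log|s|-m|}$ gives
$$h^\times(s|W)\le\eta\,\mathbb E\big|\log|s|-m\big|+\log(4/\eta). \tag{6}$$

## 3. The entropy form of the estimate

A *line* is a pair $\ell=(x,v)\in\mathbb R^{2n}$, and we write $\ell(t)=x+tv$. An *incidence law* is the law of a tame vector $(\ell,t)$. Its random point is $P=(\ell(t),t)$, and we call $t$ the *height* of $P$.

A line together with a point on it is always read in the coordinates $(x,v,t)$ or $(P,v)$. The change between these coordinates preserves volume.

Define $\theta,L,\Lambda$ by Lemma 4 with $W=\ell$, and put
$$\mu=h(v|P),\qquad M=h(x|v)-n\theta,\qquad u=\mu-M,\qquad g=h(v)-M.$$
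Informally, $g$ and $u$ are normalized logarithms of the number of directions and of the number of lines through a point. Computing $h(\ell,t)$ in both coordinate systems gives
$$h(P)=h(v)+h(x|v)+\theta-\mu. \tag{7}$$

Let $K(a)$ be the following statement: *there is a constant $C$ such that every incidence law satisfies*
$$D:=ag-u\ge-C.$$
Throughout, we write $c=1-a$.

**Lemma 5.** *If $0<a<1$, then $K(a)$ implies (1) for $p=1+cn$.*

*Proof.* Here $q=p/c$ and $r=p/a$. By (7), $K(a)$ says that
$$h(P)\ge p\theta+c\,h(v)+a\,h(x|v)-C.$$
Equivalently,
$$h(\ell,t)\le\tfrac1ph(P)+\tfrac1{q'}h(v)+\tfrac1{r'}h(x|v)+C. \tag{8}$$
Let $f,G\ge0$ be compactly supported simple functions with $S=\int G\,Xf>0$. The density $S^{-1}f(x+tv,t)G(x,v)$ defines an incidence law, and
$$\log S=h(\ell,t)+\mathbb E\log f(P)+\mathbb E\log G(\ell).$$
Put $N(v)=\|G(\cdot,v)\|_{r'}$. Three applications of (5) give
$$\begin{aligned}
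\tfrac1ph(P)+\mathbb E\log f(P)&\le\log\|f\|_p,\\
\tfrac1{r'}h(x|v)+\mathbb E\log G(\ell)&\le\mathbb E\log N(v),\\
\tfrac1{q'}h(v)+\mathbb E\log N(v)&\le\log\|N\|_{q'}.
\end{aligned}$$
With (8), these give $S\le e^C\|f\|_p\|G\|_{L^{q'}_vL^{r'}_x}$. Duality and monotone convergence give (1). ∎

Fix an incidence law. To *draw a point on* a line is to sample its height from the conditional law of $t$ given $\ell$. To *draw a line through* a point is to sample its direction from the conditional law of $v$ given $P$. Each draw is conditionally independent of everything constructed earlier, given the line or point in question.

Suppose $Z=(z,\tau)$ is a second point drawn on $\ell$. Then $z=\ell(t)+(\tau-t)v$, so a change of variables gives
$$h(Z|P)=\mu+\theta+nL. \tag{9}$$
By (7) and (9),
$$h(P)-h(Z|P)=g-2u-n\Lambda. \tag{10}$$
The left side is nonnegative and $\Lambda\ge-C$, so $K(\frac12)$ holds. Also $K(1)$ holds, because $\mu\le h(v)$. Since $D$ is affine in $a$, **the set of $a$ for which $K(a)$ holds is an interval containing $[\frac12,1]$.**

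## 4. Conditioning and transport

In §§4–6 we fix $\frac25<a\le\frac12$ and **assume $K(a)$**. Constants may depend on $n$, on $a$ and on the constant in $K(a)$, but never on the incidence law.

We write $A\preceq B$ if, for every $\eta>0$, there is such a constant $C_\eta$ with
$$A\le B+\eta\Lambda+C_\eta.$$
These relations can be added and multiplied by positive constants. Since $\Lambda\ge-C$, the inequality $A\le B+C$ implies $A\preceq B$.

**Lemma 6 (conditioning).** *Let $(\omega,\ell,\tau)$ be tame, where $(\ell,\tau)$ has the given incidence law. Let $Z=(\ell(\tau),\tau)$ and*
$$I=I(\ell;\omega),\quad i=I(\ell;\omega|Z),\quad J=I(\tau;\omega|\ell),\quad\Delta=I(x;\omega|v).$$
*Let $g_\omega,D_\omega$ be the values of $g,D$ for the conditional law of $(\ell,\tau)$ given $\omega$, averaged over $\omega$. Then*
$$g_\omega=g-I+2\Delta-nJ,\qquad D_\omega=D+i-aI+cnJ-(1-2a)\Delta. \tag{11}$$
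*Consequently,*
$$aI\le i+D+cnJ+C. \tag{12}$$

*Proof.* Conditioning on $\omega$ decreases $h(v)$, $h(x|v)$, $\theta$ and $\mu$ by $I-\Delta$, $\Delta$, $J$ and $i$ respectively. Since $D=a\,h(v)+cM-\mu$, this gives (11). Applying $K(a)$ to almost every conditional law gives $D_\omega\ge-C$. As $(1-2a)\Delta\ge0$, (12) follows. ∎

The next lemma produces variables $\omega$ for which $i$ is small.

**Lemma 7 (transport).** *Let $(\zeta,b,s,Y)$ be tame, where $\zeta$ is a possibly empty vector, $b\in\mathbb R^n$, $s\in\mathbb R$, and $Y=(y,t)$ has the law of $P$. Put*
$$\omega=(\zeta,t,s,b+sy).$$
*Draw $\ell=(x,v)$ through $Y$, and draw $Z=(z,\tau)$ on $\ell$. Define $\tilde s$ and $\tilde\omega$ in one of three ways.*

- *(a) Draw another point on $\ell$, of height $T$, and put*
$$\tilde s=s\,\frac{t-\tau}{T-\tau},\qquad\tilde\omega=(\zeta,t,T,\tilde s,b+\tilde s\,\ell(T)).$$
- *(b) Use the same formulas with a real constant $T$, which is omitted from $\tilde\omega$.*
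- *(c) Put $\tilde s=s(t-\tau)$ and $\tilde\omega=(\zeta,t,\tilde s,b+\tilde sv)$.*

*Then $(\tilde\omega,\ell,\tau)$ is tame, and*
$$I(\ell;\tilde\omega|Z)=I(\ell;\omega|Z)+\chi\le I(\ell;\omega)+\chi.$$
*Here $\chi=0$ in cases (b) and (c), while $0\le\chi\le\min\{\Lambda+C,\ I(\ell;t)\}$ in case (a).*

*Proof.* The vector $(\zeta,b,s,\ell,t,\tau)$, with $T$ added in case (a), is tame by Lemma 3. It is birationally equivalent to $(\tilde\omega,\ell,\tau)$.

The vector $s(y-z)=s(t-\tau)v$ equals $\tilde s(\ell(T)-z)$ in cases (a) and (b). It equals $\tilde sv$ in case (c). Therefore, given $Z$, the variable $\tilde\omega$ carries the same information as $\omega$ in cases (b) and (c), and as $(\omega,T)$ in case (a).

This proves the equality. In case (a) the extra term is
$$\chi=I(\ell;T|Z,\omega)=h(T|Z,\omega)-\theta.$$
It is at most $h(T|t,\tau)-\theta\le\Lambda+C$ by Lemma 4. It is also at most $h(T)-\theta=I(\ell;t)$.

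Finally, $I(\ell;\omega|Z)\le I(\ell,Z;\omega)=I(\ell;\omega)$. ∎

## 5. A walk with three steps

Start with $(\ell_0,P_0)$ distributed according to the incidence law, and draw $Z_0$ on $\ell_0$. For $k=1,2,3$ in turn, draw $\ell_k$ through $P_{k-1}$ and then $Z_k$ on $\ell_k$. For $k=1,2$, also draw $P_k$ on $\ell_k$. Write
$$P_k=(y_k,t_k),\qquad Z_k=(z_k,\tau_k).$$
Let $t_3$ be an **arbitrary real constant**, and put $y_3=\ell_3(t_3)$.

Let $b$ be the direction of $\ell_0$, and define
$$s_0=\frac1{\tau_0-t_0},\qquad s_k=s_{k-1}\frac{t_{k-1}-\tau_k}{t_k-\tau_k},\qquad\omega_k=(t_0,\dots,t_k,s_k,b+s_ky_k).$$
The constant $t_3$ is omitted from $\omega_3$.

The configuration is tame in the coordinates $(b,P_0,P_1,P_2,y_3,\tau_0,\dots,\tau_3)$. In these coordinates $\tau_0$ may be birationally replaced by any $s_k$. Thus $\omega_k$ arises from $\omega_{k-1}$ as in Lemma 7, by case (a) for $k=1,2$ and by case (b) for $k=3$.

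Let $I_k,i_k,J_k,\Delta_k$ be the quantities of Lemma 6 for $(\omega_k,\ell_k,\tau_k)$. Define also
$$e=I(\ell_1;\omega_0|Z_1),\qquad\varepsilon_k=I(\ell_{k+1};\omega_k),\qquad\gamma_k=I(\ell_k;\omega_k|P_k)\qquad(k=1,2).$$
Lemma 7 gives
$$i_1\le e+\Lambda+C,\qquad i_2\le\varepsilon_1+\Lambda+C,\qquad i_3\le\varepsilon_2. \tag{13}$$
Finally, let $\mathcal F=(\ell_0,P_0,\ell_1,P_1,\ell_2,P_2,\ell_3)$ and $\sigma_k=h^\times(s_k|\mathcal F)$.

**Lemma 8.** *The following hold:*
$$I_k=\varepsilon_k+\gamma_k\qquad(k=1,2), \tag{14}$$
$$e\preceq g-2u-(n-1)\Lambda, \tag{15}$$
$$\gamma_1\ge u+n\Lambda,\qquad\gamma_1+\gamma_2\ge u+n\Lambda+e, \tag{16}$$
$$J_1+\dots+J_k\le\Lambda+\sigma_k\quad(k=1,2,3),\qquad\sigma_1,\sigma_2\preceq0. \tag{17}$$

*Proof of (14).* The height $t_k$ is a coordinate of $\omega_k$. Given $t_k$, the vector $y_k$ is a function of $\ell_k$. Hence
$$I(\ell_k;\omega_k)=I(\ell;t)+I(y_k;\omega_k|t_k)+I(\ell_k;\omega_k|P_k).$$
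The same identity holds with $\ell_{k+1}$ in place of $\ell_k$, and then the last term vanishes. Subtracting gives (14).

*Proof of (15).* Since $b+s_0y_0=s_0z_0$, the variable $\omega_0$ is equivalent to $(t_0,Z_0)$. Also
$$h(t_0,Z_0|\ell_1,Z_1)=\theta+h(Z_0|P_0).$$
Therefore
$$e=h(t_0,Z_0|Z_1)-\theta-h(Z_0|P_0). \tag{18}$$
The first term is at most $h(P)+h(t_0|\tau_0,\tau_1)$. By (10), it suffices to show that $h(t_0|\tau_0,\tau_1)\preceq L$.

For $0<\eta<1$, apply (5) conditionally with
$$w(t)=\big(|t-\tau_0||t-\tau_1|\big)^{-(1+\eta)/2},\qquad\int w=C_\eta|\tau_0-\tau_1|^{-\eta}.$$
This gives
$$h(t_0|\tau_0,\tau_1)\le(1+\eta)L-\eta\,\mathbb E\log|\tau_0-\tau_1|+C_\eta.$$
Given $P_0$, the heights $\tau_0,\tau_1$ are independent and identically distributed. Lemma 4 with $W=P_0$ gives
$$\mathbb E\log|\tau_0-\tau_1|\ge h(\tau_0|P_0)-C\ge\theta-C.$$
Hence $h(t_0|\tau_0,\tau_1)\le L+\eta\Lambda+C_\eta$, as required.

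*Proof of (16).* Put $\beta_k=h(t_0,\dots,t_{k-1},b\,|\,P_k)$ for $k=0,1,2$, so that $\beta_0=\mu$. Given $P_k$, the variable $\omega_k$ determines $t_0,\dots,t_{k-1}$ and $b$. For $k=1,2$, the Markov property gives
$$h(t_0,\dots,t_{k-1},b\,|\,\ell_k,P_k)=\theta+\beta_{k-1}.$$
Hence $\gamma_k\ge\beta_k-\beta_{k-1}-\theta$. Moreover,
$$\begin{aligned}
\beta_k&\ge h(t_0,\dots,t_{k-1},\ell_0|P_k)-h(x|v)\\
&=h(P_0,t_1,\dots,t_{k-1}|P_k)+\mu-h(x|v).
\end{aligned}$$
It follows that
$$\gamma_1\ge h(P_0|P_1)-\theta-h(x|v),\qquad\gamma_1+\gamma_2\ge h(P_0,t_1|P_2)-2\theta-h(x|v).$$
By (9), $h(P_0|P_1)=\mu+\theta+nL$. The triples $(P_0,P_1,P_2)$ and $(Z_0,P_0,Z_1)$ have the same law, so (18) gives
$$h(P_0,t_1|P_2)=e+\mu+2\theta+nL.$$
Since $\mu+nL-h(x|v)=u+n\Lambda$, we obtain (16).

*Proof of (17).* Given $\mathcal F$, the heights $\tau_k$ are independent, and the law of $\tau_k$ depends only on $\ell_k$. Also $\omega_k$ is a function of $(\mathcal F,s_k)$. Thus
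$$J_k\le I(\tau_k;s_k|\mathcal F)=\sigma_k-h^\times(s_k|\mathcal F,\tau_k)=\sigma_k-\sigma_{k-1}. \tag{19}$$
The last equality holds because $s_k/s_{k-1}$ is a rational function of $(\mathcal F,\tau_k)$, and $s_{k-1}$ is independent of $\tau_k$ given $\mathcal F$. Summing (19) and using $\sigma_0=\theta-L=-\Lambda$ gives the first claim.

For $k\le2$, the variable $s_k$ is a product of at most five factors $(t-t')^{\pm1}$. In each factor, $t$ and $t'$ are conditionally independent heights on a line belonging to $\mathcal F$. Apply (6), with $m$ the corresponding signed sum of the numbers $L(\ell_j)$. The last inequality of Lemma 4 gives $\sigma_k\preceq0$. ∎

Combining (12), (13) and (14), we obtain
$$a(\varepsilon_1+\gamma_1)\le e+\Lambda+D+cnJ_1+C, \tag{20}$$
$$a(\varepsilon_2+\gamma_2)\le\varepsilon_1+\Lambda+D+cnJ_2+C, \tag{21}$$
$$aI_3\le\varepsilon_2+D+cnJ_3+C. \tag{22}$$

Define
$$\phi=1-2a-2a^2+2a^3,\qquad\psi=3+2a-a^2,\qquad\kappa=(2-a)(na-1-a).$$
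Note that $\kappa>0$ when $n\ge4$.

**Proposition 9.** *Uniformly in the constant $t_3$,*
$$a^3I_3\preceq\phi g+\psi D-\kappa\Lambda+cn\sigma_3 .$$

*Proof.* Add (20), (21) and (22) with weights $1,a,a^2$. The terms $\varepsilon_1$ and $\varepsilon_2$ cancel. Using $J_k\ge0$ and (17), we get
$$a\gamma_1+a^2\gamma_2+a^3I_3\le e+(1+a)\Lambda+(1+a+a^2)D+cn(\Lambda+\sigma_3)+C.$$
By (16),
$$a\gamma_1+a^2\gamma_2\ge a(u+n\Lambda)+a^2e.$$
Bound the remaining term $(1-a^2)e$ by (15), and substitute $u=ag-D$. The coefficients of $g$, $D$ and $\Lambda$ are then, respectively,
$$\begin{aligned}
(1-a^2)(1-2a)-a^2&=\phi,\\
2(1-a^2)+a+(1+a+a^2)&=\psi,\\
-(1-a^2)(n-1)-an+1+a+cn&=-\kappa.\qquad∎
\end{aligned}$$

With $\alpha=1/(1-a)$, the equation $\phi=0$ is the Katz–Tao cubic in (4). To go beyond it we use the term $I_3$.

## 6. Entering and leaving a subfamily

In this section $n\ge4$. Keep the walk of §5 and put $\Omega=\omega_1$. Recall that $t_1$ is a coordinate of $\Omega$.

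For almost every value of $\Omega$, the conditional law of $(\ell_1,\tau_1)$ is an incidence law. Given $\Omega$, run a new walk as in §5 **for this conditional law**, and mark its variables with primes. For its last height choose
$$t_3'=t_1,$$
which is a constant once $\Omega$ is given. By Lemma 3, $\Omega$ and the new walk are jointly tame.

Let $g',D',L',\Lambda',I_3',\sigma_3'$ denote the quantities of the new walk, averaged over $\Omega$. In particular,
$$g'=g_{\omega_1},\qquad D'=D_{\omega_1},\qquad I_3'=I(\ell_3';\omega_3'|\Omega),\qquad\Lambda'\ge-C.$$
Averaging Proposition 9 gives
$$a^3I_3'\le\phi g'+\psi D'-\tfrac\kappa2\Lambda'+cn\sigma_3'+C. \tag{23}$$

**Proposition 10.** *We have*
$$a^4(I_1-\Delta_1)\preceq a^3(\varepsilon_1+D)+\phi g'+\psi D'.$$

*Proof.* By construction,
$$(\Omega,\ell_3',\tau_3')\ \text{ has the same law as }\ (\omega_1,\ell_1,\tau_1). \tag{24}$$
Hence $Y=(\ell_3'(t_1),t_1)$ has the law of $P$. Using the **original** incidence law, draw $\ell^*=(x^*,v^*)$ through $Y$. Then draw a point $Z^*$ on $\ell^*$, of height $\tau^*$.

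Apply Lemma 7(c) with $b=b'$ and $s=s_3'$. Take $\zeta$ to consist of $t_0',t_1',t_2'$ and all coordinates of $\Omega$ except $t_1$. The tameness hypothesis holds by the choice of coordinates described in §5. The input variable of the lemma is $(\Omega,\omega_3')$, and its output is
$$s^*=s_3'(t_1-\tau^*),\qquad\omega^*=(\Omega,t_0',t_1',t_2',s^*,b'+s^*v^*).$$
Let $I^*,i^*,J^*$ be the quantities of Lemma 6 for $(\omega^*,\ell^*,\tau^*)$. We estimate each in turn.

*The term $i^*$.* By (24), $(\Omega,\ell^*)$ has the law of $(\omega_1,\ell_2)$. Given $(\Omega,\ell_3')$, the line $\ell^*$ is independent of $\omega_3'$. Lemma 7 and data processing give
$$i^*\le I(\ell^*;\Omega)+I(\ell^*;\omega_3'|\Omega)\le\varepsilon_1+I_3'. \tag{25}$$

*The term $I^*$.* Write
$$s^*=\frac{(t_0'-\tau_1')(t_1'-\tau_2')(t_2'-\tau_3')}{(\tau_0'-t_0')(t_1'-\tau_1')(t_2'-\tau_2')}\cdot\frac{t_1-\tau^*}{t_1-\tau_3'}. \tag{26}$$
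Each factor in the first fraction is a difference of two heights drawn independently on a primed line, under the conditional law. The logarithm of its modulus therefore has mean $L'$.

The triples $(\ell^*,t_1,\tau^*)$ and $(\ell_3',t_1,\tau_3')$ are each distributed as a line with two independently drawn heights under the original law. For the second triple this follows from (24). So for each factor in the second fraction the corresponding mean is $L$. Consequently $\mathbb E\log|s^*|=0$.

Given $\omega^*$, both $s^*$ and $b'+s^*v^*$ are known. Hence
$$h(v^*|\omega^*)=h(b'|\omega^*)-n\,\mathbb E\log|s^*|\le h(b'|\Omega)=h(v)-(I_1-\Delta_1).$$
Therefore
$$I^*\ge I(v^*;\omega^*)\ge I_1-\Delta_1. \tag{27}$$

*The term $J^*$.* Let $\mathcal F^*=(\Omega,\mathcal F',\ell^*)$ and $\sigma^*=h^\times(s^*|\mathcal F^*)$. Given $\mathcal F^*$, the heights $\tau_0',\dots,\tau_3',\tau^*$ are independent. The law of $\tau^*$ depends only on $\ell^*$, and the law of $\tau_k'$ depends only on $(\Omega,\ell_k')$. In particular $h^\times(s_3'|\mathcal F^*)=\sigma_3'$. The argument for (19) now gives
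$$J^*\le\sigma^*-\sigma_3'. \tag{28}$$

Apply Lemma 4 to each of the eight factors in (26). Use $W=(\Omega,\ell_k')$ for the six factors in the first fraction, and $W=\ell^*$ or $W=\ell_3'$ for the other two. This yields a function $m$ of $\mathcal F^*$ with
$$\mathbb E\big|\log|s^*|-m\big|\le48\Lambda'+16\Lambda+C.$$
By (6), for every $\eta>0$,
$$\sigma^*\le\eta(\Lambda+\Lambda')+C_\eta. \tag{29}$$

*Conclusion.* Insert (25) and (27) into (12), and multiply by $a^3$. Since $a^3J^*\le J^*$, (28) gives
$$a^4(I_1-\Delta_1)\le a^3(\varepsilon_1+D)+a^3I_3'+cn(\sigma^*-\sigma_3')+C.$$
Now apply (23). The terms $\sigma_3'$ cancel. By (29) and $\Lambda'\ge-C$, the remaining terms satisfy $cn\sigma^*-\frac\kappa2\Lambda'\preceq0$. ∎

**Proposition 11.** *Let $n\ge4$ and $\frac25<a\le\frac12$. Then $K(a)$ implies $K\big(a+\Phi(a)/\Psi(a)\big)$, where*
$$\Psi(a)=11+6a-5a^2+2a^3+2a^4-2a^5>0.$$

*Proof.* Define
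$$A=1+a+a^4,\qquad B=c\psi-\phi=2+a-a^2-a^3,\qquad R=\psi-aA=3+a-2a^2-a^5 .$$
These numbers are positive, and $cA\le1\le B$. We also have $a^4+\phi+a\psi=A+a^3$.

In Proposition 10, substitute the expressions (11) for $g'$ and $D'$. The result is
$$(A+a^3)I_1-a^3\varepsilon_1\preceq\phi g+(\psi+a^3)D+\psi i_1+nBJ_1+\big[a^4+2\phi-(1-2a)\psi\big]\Delta_1.$$
The bracket equals $a^4-2a^2-(1-2a)(1+a)^2$, which is negative. We may therefore drop the last term. Using (14) on the left and (13) on the right gives
$$A\varepsilon_1+(A+a^3)\gamma_1\preceq\phi g+(\psi+a^3)D+\psi(e+\Lambda)+nBJ_1.$$

Add $A$ times (21), and discard $\varepsilon_2\ge0$. By (17),
$$BJ_1+cAJ_2\le B(J_1+J_2)\preceq B\Lambda.$$
We obtain
$$(A+a^3)\gamma_1+aA\gamma_2\preceq\phi g+(\psi+A+a^3)D+\psi e+(\psi+A+nB)\Lambda.$$

By (16), the left side is at least $(A+a^3)(u+n\Lambda)+aAe$. After rearranging, $e$ appears on the right with the positive coefficient $R$. Apply (15) and substitute $u=ag-D$. This gives
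$$0\preceq\big[\phi+(1-2a)R-a(A+a^3)\big]g+\big[\psi+2(A+a^3)+2R\big]D-\kappa_1\Lambda, \tag{30}$$
where
$$\begin{aligned}
\kappa_1&=n(R+A+a^3-B)-(R+\psi+A)\\
&=n(2+a-a^2+2a^3+a^4-a^5)-(7+4a-3a^2+a^4-a^5).
\end{aligned}$$

The two brackets in (30) expand to $\Phi(a)$ and $\Psi(a)$. For $n\ge4$,
$$\kappa_1\ge1-a^2+8a^3+3a^4-3a^5>0.$$
Taking $\eta=\kappa_1$ in (30) gives $\Phi(a)g+\Psi(a)D\ge-C$ for every incidence law. Dividing by $\Psi(a)$ gives the claim. ∎

## 7. Proofs of the main results

**Proof of Theorem 1 for $d\ge5$.** Let $a_0\le\frac12$ be the infimum of the interval on which $K(a)$ holds. Suppose that $a_0>a_*$.

Choose $a_j\in[a_0,\frac12]$ such that $K(a_j)$ holds and $a_j\to a_0$. Since $a_*>\frac25$, Proposition 11 shows that $K$ holds at $a_j+\Phi(a_j)/\Psi(a_j)$. These numbers converge to $a_0+\Phi(a_0)/\Psi(a_0)<a_0$, a contradiction.

Thus $K(a)$ holds for all $a_*<a\le1$. Lemma 5 gives (1) for $1<p<p_*(d)$.

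**Proof of Theorem 1 for $d=3,4$.** Assume $K(a)$ with $\frac25<a\le\frac12$, and use only the first step of the walk. Lemmas 6 and 7(a), with (14), give
$$a(\varepsilon_1+\gamma_1)\le e+\chi+D+cnJ_1+C.$$
Here $\chi\le\Lambda+C$, and also $\chi\le I(\ell;t)=I(\ell_2;t_1)\le\varepsilon_1$. Hence
$$a\gamma_1\le e+c\Lambda+D+cnJ_1+C.$$
Applying (15), (16) and (17), we obtain
$$0\preceq(1-2a-a^2)g+(3+a)D-\big((2n+1)a-2\big)\Lambda.$$
Since $(2n+1)a>2$ for $n\ge2$, the statement $K(a)$ implies
$$K\Big(a+\frac{1-2a-a^2}{3+a}\Big).$$
The infimum argument above gives $K(a)$ for $\sqrt2-1<a\le1$. Lemma 5 finishes the proof. ∎

**Proof of Corollary 2.** Consider a $\delta$-tube in direction $(v,1)$, with $|v|\le1$. It is covered by the lines $(x,v)$ with $x$ in a ball of radius $C\delta$. By Hölder's inequality, the average of $|f|$ over the tube is at most
$$C\delta^{-n/r}\big\|X|f|(\cdot,v)\big\|_r .$$
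Since $n/r=d/p-1$, (1) gives (2) on a cap of directions. Finitely many rotations of this cap cover the sphere.

By Bourgain [2] (see also [13, §1]), estimate (2) implies that Kakeya sets have Hausdorff dimension at least $p$. Let $p\to p_*(d)$. ∎
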